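\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,stmaryrd}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\bp}{\bar\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\bg}[1]{\llbracket#1\rrbracket}
\newcommand{\cB}{\mathcal B}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}\newcommand{\cW}{\mathcal W}
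\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\fe}{\mathfrak e}\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}\newcommand{\fs}{\mathfrak s}
\newcommand{\fN}{\mathfrak N}\newcommand{\fS}{\mathfrak S}

\title[Global solutions of free-boundary elastodynamics]{Global Well-posedness of Free-Boundary Incompressible Elastodynamics with Surface Tension outside a Cavity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study two-dimensional incompressible neo-Hookean elastodynamics outside a cavity, with surface tension and the natural force balance law on the free boundary. For every positive surface tension, we prove that small compatible perturbations of a circular cavity exist for all time, that the cavity returns to a circle, and that the displacement scatters to a free shear wave. No viscosity, damping, symmetry or irrotationality is assumed. The main observation is that the force balance law identifies the boundary value of the vorticity with the rotation of the free surface. A Morawetz estimate for the vorticity then shows that the surface energy is radiated into the solid, without loss of derivatives. Far from the cavity, we use a critical estimate for the radial components of the motion, which needs no scaling vector field.
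\end{abstract}

\maketitle

\section{Introduction}
An incompressible neo-Hookean material of unit density and unit shear modulus, filling a moving domain $\Omega(t)\subset\R^2$, is governed by
\begin{equation}\label{euler}
\begin{cases}
\pa_tu+u\cdot\na u+\na p=\Div(FF^{T})&\text{in }\Omega(t),\\
\pa_tF+u\cdot\na F=\na u\,F&\text{in }\Omega(t),\\
\Div u=0,\quad\Div F^{T}=0&\text{in }\Omega(t).
\end{cases}
\end{equation}
The unknowns are the velocity $u$, the pressure $p$ and the deformation tensor $F$, with $\det F=1$. The boundary $\Gamma(t)$ moves with the material and satisfies the force balance law
\begin{equation}\label{balance}
(FF^{T}-pI)\nu=\sigma H\nu\quad\text{on }\Gamma(t),
\end{equation}
where $\nu$ is the outward normal, $H=-\na\cdot\nu$ is the curvature, and $\sigma>0$ is the surface tension.

In the whole plane, small solutions of \eqref{euler} are global by a theorem of Lei \cite{Lei}. Under \eqref{balance}, Gu and Lei \cite{GL} proved local well-posedness in a periodic strip. It is natural to ask whether global existence survives in the presence of the free boundary. As far as we know, no such result has been available without viscosity. The difficulty is that a free elastic surface carries Rayleigh waves, which do not follow the bulk waves to infinity and which interact at quadratic order.

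In this paper we prove global existence and asymptotic stability for a body filling the exterior of a cavity.

\subsection{Reformulation in Lagrangian coordinates}
Let $\Omega=\{|x|>1\}$ and $\Gamma=\{|x|=1\}$. We use polar coordinates $(r,\theta)$ and write $b^\perp=(-b_2,b_1)$. For the flow map $\eta(t,\cdot):\Omega\to\Omega(t)$, put
\[
F=\na\eta,\quad A=\cof F,\quad J=\det F,
\]
and on $\Gamma$ put $\ell=|\pa_\theta\eta|$, $\tau=\pa_\theta\eta/\ell$ and $n=-\tau^\perp$. Then $Ae_r=\ell n$ on $\Gamma$. Allowing for a body force $\mathfrak f$, the problem becomes
\begin{equation}\label{main}
\begin{cases}
\Box\eta+A\na p=\mathfrak f&\text{in }\Omega,\\
\det\na\eta=1&\text{in }\Omega,\\
-\pa_r\eta-p(\pa_\theta\eta)^\perp=\sigma\pa_\theta\tau&\text{on }\Gamma,\\
(\eta,\pa_t\eta)|_{t=0}=(\eta_0,v_0),
\end{cases}
\end{equation}
where $\Box=\pa_t^2-\Delta$. Apart from the force and the reference domain, this is the system of \cite{GL}, whose pressure is $p-1$.

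We consider motions of finite kinetic energy. These conserve the area of the cavity, and the pressure at infinity is not prescribed. For $\mathfrak f=0$, the circular cavity of radius $a$ is the equilibrium
\begin{equation}\label{equil}
\eta_a=\sqrt{r^2+a^2-1}\,e_r,\qquad
p_a=\frac1{a^2}-\frac\sigma a-\int_1^r\frac{(a^2-1)^2\,ds}{s(s^2+a^2-1)^2}.
\end{equation}
In particular $(\eta_1,p_1)=(x,1-\sigma)$.

\subsection{Main results}
Let $\pa=(\pa_t,\pa_1,\pa_2)$ and $Z=(\pa,\mathcal R)$, where the rotation field $\mathcal R$ is $\pa_\theta$ on scalars and $\mathcal Rb=\pa_\theta b-b^\perp$ on vectors. Let $\Omega_R=\{1<r<R\}$. The data must satisfy the usual compatibility conditions and be close to one of the equilibria \eqref{equil}. Such data are called admissible; see Definition \ref{adm}.

\begin{theorem}\label{thm1}
Let $\sigma>0$ and $m\ge10$. There are $N$, $\ep_0>0$ and $C$, depending only on $\sigma$ and $m$, with the following property. If $(\eta_0,v_0,\mathfrak f)$ is admissible of order $N$, size $\ep\le\ep_0$ and radius $a$, then \eqref{main} has a solution $\eta=\eta_a+w$, $p=p_a+\pi$ for all $t\ge0$, and
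\begin{multline}\label{bound}
\sum_{|\alpha|\le m}\Big(\sup_{t\ge0}\norm{\pa Z^\alpha w}_{L^2(\Omega)}^2\\
+\int_0^\infty\norm{r^{-1}\pa Z^\alpha w}_{L^2(\Omega)}^2+\norm{\na Z^\alpha\pi}_{L^2(\Omega)}^2+\norm{Z^\alpha\pi}_{L^2(\Omega_2)}^2\,dt\Big)\le C\ep^2.
\end{multline}
Each $\eta(t,\cdot)$ is an embedding of $\overline\Omega$. On every interval $[0,T]$, the solution is unique among those with $w\in C^3([0,T];H^6(\Omega))$, $\na\pi\in C^1([0,T];H^3(\Omega))$ and $\pi|_\Gamma\in C^1$.
\end{theorem}

\begin{theorem}\label{thm2}
For the solution of Theorem \ref{thm1}, let $c(t)$ be the mean of $\eta(t)$ on $\Gamma$. As $t\to\infty$,
\[
\norm{\pa w(t)}_{L^\infty(\Omega)}\to0,\qquad \eta(t)|_\Gamma-c(t)\to a\,e_r\quad\text{in }C^{m-2}(\Gamma).
\]
Moreover, there is a finite-energy solution $w^+$ of $\Box w^+=0$, $\Div w^+=0$ in $\R\times\R^2$ such that $\norm{\pa(w-w^+)(t)}_{L^2(\Omega)}\to0$.
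\end{theorem}

The surface tension may be arbitrarily small or large, although $\ep_0$ depends on it. The exterior geometry is essential, and we make no claim for the strip or the half-plane. The number $N$ is much larger than $m$ and has not been optimized. The proof does not assume a local existence theorem.

\subsection{Strategy of the proof}
The mechanism can be seen on a flat surface. There, a surface wave of wave number $k$ and speed $c$ satisfies
\[
(2-c^2)^2-4\sqrt{1-c^2}=\sigma|k|c^2,
\]
which has a root $0<c<1$ only if $\sigma|k|<1$. Short surface waves are thus faster than shear waves, and they radiate into the solid. Long surface waves leak as well when the boundary is a circle. We turn these two facts into a global estimate for the linearization of \eqref{main} about an arbitrary small state.

Let $W$ be the linearized displacement, and let $\omega=\curl(F^TW)$. In the interior, $\omega$ solves a wave equation from which the pressure disappears to leading order. On the boundary, the tangential part of the force balance law gives the exact relation
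\begin{equation}\label{key}
\omega=-\beta\,n\cdot\pa_\theta W,\qquad\beta\approx2.
\end{equation}
The right side is the quantity whose square is the surface energy. The Morawetz identity for $\omega$ has the boundary term $\int_\Gamma(\omega_t^2-\omega_\theta^2)$. By \eqref{key}, the first part controls the surface energy of $\pa_tW$. The second part has the wrong sign, but surface tension makes $n\cdot\pa_\theta W$ one derivative smoother than a general trace, so this part is of lower order. We obtain local energy decay without loss of derivatives, up to terms of lower order. Those are removed by a resolvent estimate for the circular cavity.

Far from the cavity, waves decay only like $r^{-1/2}$. However, each nonlinear term either contains a radial component $e_r\cdot\pa w$ or points in the radial direction. We prove that radial components obey a critical Morawetz estimate and that radial sources are acceptable in the dual norm. This is enough to treat the far field as a perturbation.

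The two regions are joined by a Neumann series, and a Nash--Moser iteration on $[0,\infty)$ produces the solution.

\subsection{A review of related results}
For the Cauchy problem, small global solutions were constructed by Sideris and Thomases \cite{ST} in three dimensions and by Lei \cite{Lei} in two; see also Wang \cite{Wang}, Cai \cite{Cai} and Zhang and Zhou \cite{ZZ}. Our Lemma \ref{null} is a form of Lei's strong null structure.

The inviscid free boundary theory is local in time. For traction-free bodies, see Ebin and Simanca \cite{ES}. For other boundary conditions, in particular $F^T\nu=0$, see \cite{HW,LWZ,Xu}. Under \eqref{balance} the closest work is \cite{GL}. From it we take the orthogonality $\pa_r\eta\cdot\pa_\theta\eta=0$ on $\Gamma$ and the integration by parts behind \eqref{garding}. With viscosity, global solutions were obtained by Xu, Zhang and Zhang \cite{XZZ}.

In linear elasticity without surface tension, Rayleigh waves obstruct uniform local energy decay outside a cavity \cite{IN,SV}. Radiation damping of the shape of a gas bubble in a compressible liquid was studied at the linear level in \cite{SW,CTW}.

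We also use several classical ideas. The multiplier is that of Morawetz \cite{Mor}, and its combination with rotations goes back to Keel, Smith and Sogge \cite{KSS}. Critical angular estimates appear in \cite{RS}, and operators that change the angular mode in \cite{PST}. The gluing and the compactness argument follow \cite{SS,Burq}. Global Nash--Moser schemes originate in Klainerman \cite{Kl}. Ours is modeled on \cite{SR}, with a modified state as in \cite{CS}.

\subsection{Outline of the paper}
Section 2 fixes the notation, and Section 3 describes the data. Section 4 contains the estimates in the whole plane. In Section 5 we state the main estimate for the linearized system, and in Section 6 we prove its part near the cavity. Section 7 completes the proofs.

\section{Notation}
We write $\jr=1+r$, $\bp=r^{-1}\pa_\theta$, $b^r=b\cdot e_r$, $b^\theta=b\cdot e_\theta$ and $\na^\perp=(-\pa_2,\pa_1)$. The operators $\pa_r,\pa_\theta$ act on Cartesian components. The Leray projection in $\R^2$ is $\mathbb P$. The norm of $L^p_tL^q_x$ is $\norm\cdot_{p,q}$, and that of $H^s(\Gamma)$ is $|\cdot|_s$. Implicit constants may depend on $\sigma$ and on the number of derivatives, but never on the time interval.

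For functions on $\R\times\R^2$, define
\begin{align*}
\norm b_{\cB}&=\norm b_{\infty,2}+\norm{\jr^{-1}b}_{2,2}+\norm{\jr^{-1/2}b^r}_{2,2},\\
\norm f_{\cF}&=\norm f_{2,2}+\inf_{f=f_1+f_2}\big(\norm{f_1}_{1,2}+\norm{\jr f_2^\theta}_{2,2}+\norm{\jr^{1/2}f_2^r}_{2,2}\big),\\
\norm h_{\cH}&=\norm h_{2,2}+\norm{\pa_th}_{L^2\dot H^{-1}}+\norm{\Box h}_{L^2\dot H^{-1}}.
\end{align*}
Thus $|\iint f\cdot b|\ls\norm f_\cF\norm b_\cB$. For a pair $V=(W,q)$ and a radial set $D\subset\R^2$, let
\begin{align*}
[V]_{k;D}&=\sum_{|\alpha|\le k}\Big(\norm{1_D\pa Z^\alpha W}_\cB+\norm{1_D(\Div Z^\alpha W,\Box Z^\alpha W,\na Z^\alpha q)}_{2,2}\Big),\\
\norm V_{\cX}&=[V]_{0;\R^2}+\norm{1_{r<2}\,q}_{2,2}+\norm{\Box W+\na q}_\cF+\norm{\Div W}_\cH,\\
\norm V_\cW&=\norm{\jr^2(\pa W,\na q)}_{\infty,\infty}+\norm q_{\infty,\infty}.
\end{align*}
A superscript $k$, as in $\cX^k$, means that we sum over the derivatives $Z^\alpha$ with $|\alpha|\le k$. The norm of the sum space $\cX^k+\cW^k$ is $\bg\cdot_k$. Finally, $\cY^k$ consists of triples $(f,h,g)$, where $f\in\cF^k$ is defined on $\Omega$, $h\in\cH^k$ is defined on $\R^2$, and $g\in H^k(\R\times\Gamma)$.

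Displacements and pressures will be extended to the whole plane. We extend $U_a=(\eta_a-x,\,p_a-1+\sigma)$ by cutting off the formulas \eqref{equil} inside the disc. Then $\bg{U_a}_k\ls|a-1|$ for $a$ near $1$.

We fix a radial cut-off $\chi$, equal to $1$ for $r\le2$ and to $0$ for $r\ge3$.

\section{The compatibility condition for the initial data}
As in \cite[Section 3]{GL}, the equations determine the time derivatives of $(\eta,p)$ at $t=0$, and these have to satisfy the differentiated boundary conditions. The first such condition is $\pa_r\eta_0\cdot\pa_\theta\eta_0=0$ on $\Gamma$. We state all of them at once.

\begin{definition}\label{adm}
The triple $(\eta_0,v_0,\mathfrak f)$ is \emph{admissible} of order $N$, size $\ep$ and radius $a$ if there is a pair $(w^0,\pi^0)$ on $[0,1]\times\Omega$ with two properties.

(i) The pair $(\eta_a+w^0,p_a+\pi^0)$ takes the data $(\eta_0,v_0)$. At $t=0$ it satisfies the first three equations of \eqref{main} and their time derivatives of order at most $N$.

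(ii) We have
\[
|a-1|+\sum_{|\alpha|\le2N}\Big(\norm{Z^\alpha(w^0,\na\pi^0)}_{L^2([0,1]\times\Omega)}+\norm{Z^\alpha\pi^0}_{L^2([0,1]\times\Omega_2)}+\norm{Z^\alpha\mathfrak f}_{L^1([0,\infty);L^2(\Omega))}\Big)\le\ep.
\]
\end{definition}

For regular data one takes for $(w^0,\pi^0)$ the Taylor polynomial computed from the equations. There are many admissible data with $\mathfrak f=0$. Indeed, an equilibrium together with any small force in $C_c^\infty((0,1)\times\overline\Omega)$ is admissible, with $w^0=\pi^0=0$. By Theorem \ref{thm1} with $m$ large, the state reached at $t=1$ is admissible of any prescribed order, with no force.

\section{Preliminaries}
\subsection{Smoothing operators}
The norms of $\cX$, $\cW$, $\cF$ and $\cH$ are invariant under time translations and rotations. Spatial translations by $|y|\le1$ act boundedly, because $|e_r(x+y)-e_r(x)|\ls\jr^{-1}$. The fields $Z$ generate these motions.

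Let $\cS_\nu$, $\nu\ge1$, be the composition of convolutions in $t$, in $x$ and over rotations. We use smooth compactly supported kernels of width $1/\nu$, with integral one and sufficiently many vanishing moments. The kernel in $x$ is radial, and the kernel in $t$ is supported in $t\ge0$. Then $\cS_\nu$ preserves vanishing for $t\le0$, and Taylor's formula gives, in each scale and any fixed range of indices,
\begin{equation}\label{smooth}
\norm{\cS_\nu u}_{k+j}\ls\nu^j\norm u_k,\qquad\norm{u-\cS_\nu u}_k\ls\nu^{-j}\norm u_{k+j}.
\end{equation}
The usual interpolation inequalities follow for $\cX^k$, $\bg\cdot_k$ and $\cY^k$. For the last of these we first extend $f$ across $\Gamma$.

\subsection{Null form estimates}
For $U=(w,\pi)$ and $V=(W,q)$, define
\[
B(U,V)=(B_1,B_2)=\big(\cof\na w\,\na q+\cof\na W\,\na\pi,\ \ \cof\na w:\na W\big).
\]
This bilinear map is symmetric and obeys the Leibniz rule for $Z$.

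\begin{lemma}\label{null}
We have $\norm{B_1}_\cF+\norm{B_2}_\cH\ls\bg U_3[V]_{0;\R^2}$. If $\na w$ and $\na\pi$ vanish for $r<2$, then $\R^2$ may be replaced by $\{r>3/2\}$.
\end{lemma}
\begin{proof}
Put $Gw=|\Div w|+|e_r\cdot\pa w|$. In the polar frame, every entry of $\na w$ except $e_\theta\cdot\pa_rw$ is $O(Gw)$. Hence, for any vector $b$,
\begin{equation}\label{alg}
(\cof\na w)b=-(e_\theta\cdot\pa_rw)\,b^\theta e_r+O(Gw\,|b|),\qquad
|(\cof\na w)^Tb|\ls|\na w||b^r|+Gw\,|b|.
\end{equation}
Suppose first that $U\in\cX^3$. Sobolev's inequality in $(r,\theta)$ on annuli of unit width gives
\[
\norm{\jr^{1/2}\pa w}_{\infty,\infty}+\norm{Gw}_{2,\infty}+\norm{\jr^{1/2}(\na\pi,\Box w)}_{2,\infty}\ls\norm U_{\cX^2},
\]
and likewise with one more derivative. Also $\norm{\jr^{-1/2}GW}_{2,2}\ls[V]_{0;\R^2}$.

By \eqref{alg}, $B_1$ is the sum of a radial field of size $|\na w||\na q|+|\na W||\na\pi|$ and a field of size $Gw|\na q|+GW|\na\pi|$. By H\"older's inequality, the first belongs to $\jr^{-1/2}L^2L^2$ and the second to $L^1L^2\cap L^2L^2$.

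Next, $B_2=\Div((\cof\na w)^TW)=\Div((\cof\na W)^Tw)$. Therefore
\begin{align*}
\pa B_2&=\Div\big((\cof\na w)^T\pa W+(\cof\na W)^T\pa w\big),\\
\Box B_2&=\Div\Big((\cof\na w)^T\Box W+(\cof\na W)^T\Box w+2\sum_\beta\pm(\cof\na\pa_\beta w)^T\pa_\beta W\Big).
\end{align*}
By \eqref{alg} again, all the fields in parentheses belong to $L^2L^2$. This proves the bound for $B_2$, since $\norm h_{L^2}=\norm{\na h}_{\dot H^{-1}}$.

If $U\in\cW^3$, the same formulas apply, and the factor $\jr^{-2}$ suffices without \eqref{alg}.

For the last statement, let $\bar V(t)$ be a smooth average of $V$ over $3/2<r<2$. Replace $V$ by $\bar V+\zeta(V-\bar V)$, where $\zeta$ rises from $0$ to $1$ across this annulus. This does not change $B(U,V)$. The new pair is controlled by $[V]_{0;\{r>3/2\}}$, by Poincar\'e's inequality and $\bar W_{tt}=\overline{\Box W}+\overline{\Delta W}$.
\end{proof}

\subsection{Morawetz estimates}
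Let $\cM=\jr^{-1}(r\pa_r+\frac12)$. For $D=\R^2$ or $D=\Omega$, integration by parts gives
\begin{equation}\label{mor}
\int_D\Box u\,\cM u=\frac d{dt}\int_Du_t\,\cM u+\int_D\Big(\frac{u_t^2+u_r^2}{2\jr^2}+\frac{2r+1}{2\jr^2}|\bp u|^2+\frac{(1-r)u^2}{4r\jr^3}\Big)+\mathfrak b.
\end{equation}
Here $\mathfrak b=0$ for $D=\R^2$, while for $D=\Omega$,
\[
\mathfrak b=\frac14\int_\Gamma\Big(u_t^2-u_\theta^2+\big(u_r+\tfrac12u\big)^2\Big).
\]

\begin{lemma}\label{plane}
Let $f\in\cF^k$ and $h\in\cH^k$ vanish for $t\le0$. The system $\Box W+\na q=f$, $\Div W=h$ in $\R\times\R^2$ has a solution vanishing for $t\le0$, and
\[
\norm{(W,q)}_{\cX^k}\ls\norm f_{\cF^k}+\norm h_{\cH^k}.
\]
The estimate also holds on $(-\infty,T]$, and for solutions that decay exponentially as $t\to-\infty$.
\end{lemma}
\begin{proof}
The fields $Z$ commute with the system, so let $k=0$. We have $W=v+\na\Delta^{-1}h$, where
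\[
\Box v=\mathbb Pf,\qquad\na q=(I-\mathbb P)f-\na\Delta^{-1}\Box h.
\]
We normalize $q$ to have mean zero on the unit disc. Both $\pa\na\Delta^{-1}h$ and $\Box\na\Delta^{-1}h$ are in $L^2L^2$, so the former is also in $L^\infty L^2$ by the energy identity. It remains to prove
\begin{equation}\label{goal}
\norm{\pa v}_\cB\ls\norm f_\cF.
\end{equation}
We work on $(-\infty,T]$ and write $v=\na^\perp\psi$. Since $\Div v=0$, the quantity $|e_r\cdot\na v|$ is comparable to $|\bp v|$. We split into the angular modes $e^{il\theta}$ of $\psi$ and of the polar components of $f$.

\emph{Case 1: the modes $|l|\ge2$, taken together.} The Cartesian components of $v$ have mean zero on circles. So on every circle the $L^2$ norms of $r^{-1}v$ and $r^{-2}\psi$ are bounded by that of $\bp v$. In particular, the zeroth-order term in \eqref{mor} is absorbed by the angular term. Put
\[
M=\norm{\pa v}_{\infty,2}+\norm{\jr^{-1}\pa v}_{2,2}+\norm{\jr^{-1/2}\bp v}_{2,2},\qquad K=\norm{\jr^{-1/2}v_t^r}_{2,2}.
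\]
The energy identity and \eqref{mor} give
\[
M^2\ls\norm f_\cF(M+K)+\Big|\iint\mathbb Pf\cdot\cM v\Big|.
\]
Now $\cM v=\na^\perp\cM\psi+E$, with $|E|\ls r^{-1}|v|+r^{-2}|\psi|$. Thus
\[
\iint\mathbb Pf\cdot\cM v=\iint f\cdot(\cM v-E)+\iint\mathbb Pf\cdot E.
\]
We have $\norm{\cM v}_\cB+\norm E_{\infty,2}+\norm{\jr^{-1/2}E}_{2,2}\ls M$. Since $\jr$ is an $A_2$ weight, $\mathbb Pf$ is bounded by $\norm f_\cF$ in $L^1L^2+\jr^{-1/2}L^2L^2$. Hence $M^2\ls\norm f_\cF(M+K)$.

To estimate $K$, let $u=\pa_\theta\psi=-rv^r$. Then $|\Box u|\le r|\mathbb Pf|$ and $|\na u|\le r|\bp v|+|v|$. Multiplying $\Box u$ by $\jr^{-3}u$, we find
\[
\iint\jr^{-3}u_t^2=\int_{t=T}\jr^{-3}uu_t+\iint\na u\cdot\na(\jr^{-3}u)-\iint\jr^{-3}u\,\Box u\ls M^2+M\norm f_\cF.
\]
The region $r<1$ is already covered by $M$. So $K^2\ls M^2+M\norm f_\cF$, and \eqref{goal} follows.

\emph{Case 2: $l=0$.} Here $v^r=0$ and $\mathbb Pf=f^\theta e_\theta$. The Cartesian components of $v$ again have mean zero. The first inequality of Case 1 gives $M^2\ls\norm f_\cF M$ directly.

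\emph{Case 3: $l=1$; the case $l=-1$ is its conjugate.} Let $\pa_\pm=\pa_1\pm i\pa_2$. The unitary multiplier $\mathcal T=\pa_+\pa_-^{-1}$ commutes with $\Box$. It maps $\psi=g(r)e^{i\theta}$ to $\tilde g(r)e^{3i\theta}$, where
\begin{equation}\label{shift}
\tilde g=g-4r^{-3}\int_0^rs^2g\,ds,\qquad g=\tilde g-4r\int_r^\infty s^{-2}\tilde g\,ds.
\end{equation}
Let $\tilde f$ be the field in the mode $l=3$ with radial profiles
\[
\tilde f^\theta=f^\theta,\qquad3i\tilde f^r=if^r+4f^\theta-4r^{-2}\int_0^rs(f^\theta+if^r)\,ds.
\]
By \eqref{shift}, $\curl\tilde f=\mathcal T\curl f$. So $\tilde v=\na^\perp\mathcal T\psi$ solves $\Box\tilde v=\mathbb P\tilde f$. Hardy's inequality gives $\norm{\tilde f}_\cF\ls\norm f_\cF$, and Case 1 applies to $\tilde v$.

It remains to return to $v$. The energies of $v$ and $\tilde v$ are equal. Since $\pa_+\psi=\pa_-\mathcal T\psi$ and $\pa_-\psi$ is radial, we have $|\na v|\ls|\na\tilde v|$ and $|\bp v|\ls|\bp\tilde v|$ pointwise. The second formula in \eqref{shift} and Hardy's inequality give
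\[
\norm{\jr^{-1/2}r^{-1}g_t}_{2,2}\ls\norm{\jr^{-1/2}r^{-1}\tilde g_t}_{2,2},
\]
which controls $v_t^r$. Finally, the identity $\pa_rg=\pa_r\tilde g+(3\tilde g+g)/r$ controls $v_t^\theta$.
\end{proof}

\subsection{A divergence-free cut-off}
\begin{lemma}\label{cut}
Let $D=\{r_1<r<r_2\}$, and let $V=(v,q)$ be defined for $r>r_1$. Suppose that $v$ is divergence-free in $D$, with zero flux through circles. Then there is $\tilde V=(\tilde v,\tilde q)$ on $\R^2$ such that:
\begin{itemize}
\item $(\tilde v,\na\tilde q)=(v,\na q)$ for $r\ge r_2$, and $\tilde V=(c(t),0)$ for $r\le r_1$;
\item $\Div\tilde v=0$ for $r<r_2$, and $[\tilde V]_{k;\{r<r_2\}}\ls[V]_{k;D}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let bars denote averages against a fixed bump function in $D$, and let $\zeta(r)$ rise from $0$ to $1$ across $D$. Write $v-\bar v=\na^\perp\psi$ with $\bar\psi=0$, and set
\[
\tilde v=\bar v+\na^\perp(\zeta\psi),\qquad\tilde q=\zeta(q-\bar q).
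\]
We have $\bar v_{tt}=\overline{\Box v}+\overline{\Delta v}$, $\na^\perp\Box\psi=\Box v-\bar v_{tt}$ and $\overline{\Box\psi}=-\overline{\Delta\psi}$. Poincar\'e's inequality therefore controls $\psi$, $\pa\psi$ and $\Box\psi$ in $H^1(D)$, and the estimate follows.
\end{proof}

\section{The linearized system}
Write $U=(\eta-x,\,p-1+\sigma)$. We do not assume that $U$ solves \eqref{main}, or that $J=1$. The linearization at $U$ is $L(U)=(L_1,L_2,L_3)$, where for $V=(W,q)$,
\begin{equation}\label{lin}
\begin{aligned}
L_1V&=\Box W+A\na q+\cof\na W\,\na p&&\text{in }\Omega,\\
L_2V&=A:\na W=\Div(A^TW)&&\text{in }\R^2,\\
L_3V&=-\pa_rW-p(\pa_\theta W)^\perp-q(\pa_\theta\eta)^\perp-\sigma\pa_\theta\big(\ell^{-1}(n\cdot\pa_\theta W)n\big)&&\text{on }\Gamma.
\end{aligned}
\end{equation}
Thus $(L_1,L_2)V=(\Box W+\na q,\Div W)+B(U,V)$. The constraint is imposed inside the disc too, in order to keep track of the area of the cavity.

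\begin{theorem}\label{tame}
For every $K$ there is $\ep_K>0$ with the following property. Suppose that $\bg U_{30}\le\ep_K$, that $\bg U_{K+30}<\infty$, and that
\begin{equation}\label{orth}
\pa_r\eta\cdot\pa_\theta\eta=0\quad\text{on }\Gamma.
\end{equation}
Then for every $y\in\cY^{K+30}$ vanishing for $t\le0$, there is a solution $V=\Psi(U)y$ of $L(U)V=y$, vanishing for $t\le0$, such that
\[
\norm V_{\cX^k}\ls\norm y_{\cY^{k+30}}+\bg U_{k+30}\norm y_{\cY^{30}}\qquad(0\le k\le K).
\]
\end{theorem}

The proof occupies Section 6 and Section 7.1. We begin with three preparations.

\emph{Weights.} Let $\Lambda\ge1$ and $\lambda_j=\Lambda^{\max(j-6,0)}$. When estimating $k$ derivatives, we assume that
\begin{equation}\label{weights}
\bg U_{j+20}\le\ep\lambda_j\qquad(0\le j\le k),
\end{equation}
with $\ep$ small. Constants will not depend on $\Lambda$. For a sequence of norms $X_j$, put
\[
X_k^*=\sum_{j\le k}\frac{\lambda_k}{\lambda_j}X_j.
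\]
Then $(X^*)^*_k\ls X_k^*$. A coefficient is called $O(\ep)$ if it is a smooth function of a few derivatives of $U$ and vanishes at $U=0$. Since $\lambda_i\lambda_j\le\lambda_{i+j}$, the Leibniz rule bounds a product of order $k$ with such a coefficient by $\ep X_k^*$. The spare derivatives in \eqref{weights} give the same bound for commutators.

\emph{Splitting.} For $U=(w,\pi)$, let $\bar w(t)$ be the mean of $w$ on the unit disc, and set
\[
U^\flat=(\chi(w-\bar w),\chi\pi),\qquad U^\sharp=U-U^\flat.
\]
By Sobolev's inequality, $\norm{U^\flat}_{\cW^j}\ls\bg U_{j+3}$. The state $U^\flat$ satisfies \eqref{orth}, and
\begin{equation}\label{split}
L(U)=L(U^\flat)+(B(U^\sharp,\cdot),0).
\end{equation}
The last term is supported in $r\ge2$.

\emph{Boundary data.} Let $\zeta_0(r)$ be a cut-off supported near $r=1$ and equal to $1$ close to it. For functions $\alpha_1,\alpha_2$ on $\R\times\Gamma$, put
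\begin{equation}\label{lift}
V_0=\Big(A^{-T}\na^\perp\big(\tfrac12(r-1)^2\zeta_0\alpha_1\big),\ \zeta_0\alpha_2\Big).
\end{equation}
Then $L_2V_0=0$ and $L_3V_0=-\alpha_1J^{-1}\pa_\theta\eta-\alpha_2(\pa_\theta\eta)^\perp$. Any boundary source can thus be traded for an interior source supported near $\Gamma$, at the cost of three derivatives.

\section{Time-independent a priori estimates near the cavity}
Throughout this section the state is $U^\flat$, so that $A=I$ and $p=1-\sigma$ for $r\ge3$. We study
\begin{equation}\label{near}
L_1V=f,\quad L_2V=0\quad\text{in }\Omega,\qquad L_3V=0\quad\text{on }\Gamma,
\end{equation}
where $f$ is supported in $t\ge0$, $r\le3$.

Let $\bar v$ be the average of $v$ against a fixed bump function in $\Omega_{5/4}$, and let $v'=v-\bar v$. We change the unknown by
\[
W=\cK v:=\bar v+A^{-T}v'.
\]
Then $A:\na W=\Div v$, and $W=v$ for $r\ge3$. Put $\xi=e_r\cdot\pa_\theta v|_\Gamma$. Since $n\cdot A^{-T}v'=\ell^{-1}e_r\cdot v'$ on $\Gamma$, we have
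\begin{equation}\label{xi}
n\cdot\pa_\theta W=\ell^{-1}\xi+O(\ep)\cdot v'.
\end{equation}

From now on a subscript $j$ on $v,q,\xi,f,\tilde f,g$ or $Y$ denotes $\pa_t^j$. At each time define
\begin{align*}
\fe_k&=\sum_{j\le k}\big(\norm{\pa v_j}_{L^2(\Omega)}+|\xi_j|_0\big),\qquad
\fs_k=\sum_{j\le k}\norm{f_j}_{H^{k-j}(\Omega)},\\
\fn_k&=\sum_{j\le k}\norm{\pa v_j}_{H^{k-j}(\Omega_5)}+\sum_{j<k}\big(\norm{q_j}_{H^{k-j}(\Omega_5)}+|\xi_j|_{k-j+1/2}\big)+|\xi_k|_0.
\end{align*}
Let $\fl_k$ be $\fe_k$ with $\Omega$ replaced by $\Omega_6$. All time norms are taken over $I=(-\infty,T]$, with $T$ arbitrary. Put
\[
\fN_k=\norm{\fn_k}_{L^2(I)}+\sup_I\fe_k,\qquad\fS_k=\norm{\fs_k}_{L^2(I)},
\]
and note that $\sup_I\fs_{k-1}\ls\fS_k$.

\begin{proposition}\label{local}
Let $k\ge6$ and $f\in H^k(\R\times\Omega)$. If $\ep$ is small, then \eqref{near} has a unique finite-energy solution vanishing for $t\le0$, and
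\[
\fN_k^*+[V]^*_{k;\{r>3/2\}}\ls\fS_k^*.
\]
\end{proposition}

We use two forms of \eqref{near}. The first is variational. Let
\[
\mathbb V=\{v\in H^1(\Omega):\Div v=0,\ v^r|_\Gamma\in H^1(\Gamma)\}.
\]
Fields in $\mathbb V$ have zero flux through circles, since they are square integrable. For $\phi\in\mathbb V$,
\begin{equation}\label{weak}
(\pa_t^2\cK v,\cK\phi)+Q(\cK v,\cK\phi)=(f,\cK\phi),
\end{equation}
where $Q$ is the symmetric form
\[
Q(W,\Phi)=\int_\Omega\big(\na W:\na\Phi-p\cof\na W:\na\Phi\big)+\sigma\int_\Gamma\ell^{-1}(n\cdot\pa_\theta W)(n\cdot\pa_\theta\Phi).
\]
With $W'=W-\bar v$, integration by parts gives
\[
-\int_\Omega p\cof\na W:\na W=\int_\Omega W'\cdot(\cof\na W\,\na p)-\int_\Gamma p\,W'\cdot(\pa_\theta W)^\perp.
\]
Expand the last integrand in the frame $(n,\tau)$, and integrate by parts the term containing $\tau\cdot\pa_\theta W$. The boundary term becomes $-2\int_\Gamma p(W'\cdot\tau)(n\cdot\pa_\theta W)+O(|W'|_0^2)$. By \eqref{xi} and the trace inequality,
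\begin{equation}\label{garding}
Q(\cK v,\cK v)\ge c\big(\norm{\na v}_{L^2(\Omega)}^2+|\xi|_0^2\big)-C\norm{v'}_{L^2(\Omega_3)}^2.
\end{equation}

By density we may take $f$ smooth. In view of \eqref{garding}, Galerkin's method \cite{LM} gives a unique solution of \eqref{weak}, with as many time derivatives in $\mathbb V$ as the coefficients allow. Rotations preserve $\mathbb V$, so difference quotients give the angular derivatives. The pressure is recovered from de Rham's theorem, and the radial derivatives from the equations. Hence all the norms above are finite on $I$, and we only have to bound them independently of $T$.

The second form of \eqref{near} moves all variable coefficients to the right:
\begin{equation}\label{flat}
\begin{cases}
\Box v+\na q=\tilde f,\qquad\Div v=0&\text{in }\Omega,\\
e_\theta\cdot\pa_rv+\xi=-g^\theta&\text{on }\Gamma,\\
q=\sigma\pa_\theta\xi-(2-\sigma)e_\theta\cdot\pa_\theta v+g^r&\text{on }\Gamma.
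\end{cases}
\end{equation}
Here $\tilde f$ is supported in $r\le3$. By \eqref{xi}, $g$ is an $O(\ep)$ combination of $v',\na v,q$ and $\pa_\theta\xi$. Therefore
\begin{equation}\label{err}
\norm{\tilde f_j-f_j}_{H^{k-1-j}(\Omega)}+|g_j|_{k-j-1/2}\ls\ep\fn_k^*\qquad(j<k).
\end{equation}

\subsection{Elliptic and pressure estimates}
\begin{lemma}\label{ell}
For $k\ge1$, at each time, $\fn_k\ls\fl_k+\fs_{k-1}+\ep\fn_k^*$. In particular $\sup_I\fn_k^*\ls\fN_k^*+\fS_k^*$.
\end{lemma}
\begin{proof}
Let $1<R<R'$ and $i\ge0$. For the Stokes system with prescribed normal component and tangential stress, the estimate of \cite{ADN} reads
\begin{multline*}
\norm{v'}_{H^{i+2}(\Omega_R)}+\norm{\na q}_{H^i(\Omega_R)}\\
\ls\norm{\Delta v-\na q}_{H^i(\Omega_{R'})}+|g^\theta|_{i+1/2}+|(v')^r|_{i+3/2}+\norm{\na v}_{L^2(\Omega_{R'})}.
\end{multline*}
By the last line of \eqref{flat}, $q$ and $g^r$ have the same mean on $\Gamma$. The same line bounds $\sigma|\xi|_{i+3/2}$ by the left side above and $|g|_{i+1/2}$. Since $\pa_\theta(v')^r=\xi+(v')^\theta$, it also bounds $|(v')^r|_{i+5/2}$. We can therefore absorb $|(v')^r|_{i+3/2}$ by interpolation, and obtain
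\begin{multline*}
\norm{(\na v,q)}_{H^{i+1}(\Omega_R)}+|\xi|_{i+3/2}\\
\ls\norm{\tilde f-v_{tt}}_{H^i(\Omega_{R'})}+|g|_{i+1/2}+\norm{\na v}_{L^2(\Omega_{R'})}.
\end{multline*}
Apply this to $(v_j,q_j)$ with $i=k-1-j$, for $j=k-1,\dots,0$ in turn, on radii decreasing from $6$ to $5$. With \eqref{err}, this gives the first claim. The second follows by summing with the weights and absorbing the $\ep$ term.
\end{proof}

Away from $\Gamma$, the pressure is one derivative better.

\begin{lemma}\label{press}
For $k\ge1$ we have, at each time,
\begin{equation}\label{pr}
\sum_{j\le k}\norm{\na q_j}_{H^{k-j}(r>5/4)}\ls\fn_k^*+\fs_k^*.
\end{equation}
Moreover, $[V]_{k;\{r>5/4\}}\ls\fN_k^*+\fS_k^*$.
\end{lemma}
\begin{proof}
Let $E=A^TA$. Multiply $L_1V=f$ by $A^T$ and take the divergence. Since $A^TW'=v'$ and the rows of $A$ are divergence-free,
\[
\Div(E\na q)=\Div Y,\qquad Y=A^T(f-\cof\na W\,\na p)+[\Box,A^T]W'.
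\]
The field $Y$ is supported in $r\le3$ and is of first order in $W$. So $\sum_{j\le k}\norm{Y_j}_{H^{k-j}}\ls\fs_k^*+\fn_k^*$.

On $\Gamma$, the constraint expresses $n\cdot\pa_rW$ in terms of $\pa_\theta W$. Hence the normal part of $L_3V=0$ gives
\[
q=\sigma\ell^{-1}\pa_\theta(\ell^{-1}n\cdot\pa_\theta W)+b\cdot\pa_\theta W,
\]
with a coefficient $b$ depending on $U$. Thus $|q_j|_{-1}\ls\fn_k^*$ for $j\le k$.

Given $\Phi\in C_c^\infty(r>9/8)$, solve $\Div(E\na\zeta)=\Div\Phi$ with $\zeta|_\Gamma=0$ and $\na\zeta\in L^2$. The $L^2(\Omega)$ norm of $\na\zeta$ and the $H^1(\Gamma)$ norm of $E\na\zeta$ are bounded by $\norm\Phi_{L^2}$. Also
\[
\int_\Omega\na q_j\cdot\Phi=\int_\Omega\big(Y_j-[\pa_t^j,E]\na q\big)\cdot\na\zeta+\int_\Gamma q_j\,e_r\cdot E\na\zeta.
\]
The commutator involves only $\na q_i$ with $i<k$, in $\Omega_3$. This bounds $\na q_j$ in $L^2(r>9/8)$.

If $|\alpha|\le k$ and $\pa^\alpha$ contains a spatial derivative, then $\norm{\pa^\alpha q}_{L^2(\Omega_5)}\ls\fn_k$. The interior estimate for the differentiated equation bounds $\na\pa^\alpha q$ on $5/4<r<4$. Since $q$ is harmonic for $r>3$, \eqref{pr} follows.

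By \eqref{pr} and the equation, $\Box W$ has $k$ derivatives in $L^2L^2$ on $5/4<r<5$. With Lemma \ref{ell}, this bounds $[V]_{k;\{5/4<r<5\}}$. Now apply Lemma \ref{cut} on $3<r<4$. The resulting pair solves the whole-plane system with $h=0$ and a source supported in $r\le4$. Lemma \ref{plane} then gives the bound for $r>4$.
\end{proof}

\subsection{Energy estimates}
\begin{lemma}\label{energy}
For $k\ge1$,
\[
\sup_I\fe_k^2\ls\big(\fS_k^*+\norm{\fn_{k-1}}_{L^2(I)}\big)\norm{\fn_k}_{L^2(I)}+\ep(\fN_k^*)^2.
\]
\end{lemma}
\begin{proof}
Let $\cK^\dagger$ be the $L^2$ adjoint of $\cK$, and put $\mathfrak a(v,\phi)=Q(\cK v,\cK\phi)$. Then \eqref{weak} reads
\[
(Mv_{tt}+M_1v_t+M_0v,\phi)+\mathfrak a(v,\phi)=(\cK^\dagger f,\phi),
\]
with $M=\cK^\dagger\cK$, $M_1=2\cK^\dagger\cK_t$ and $M_0=\cK^\dagger\cK_{tt}$. The operators $M-I$, $M_1$ and $M_0$ act within $L^2(\Omega_3)$ and are $O(\ep)$, and $M_0v=M_0v'$. By \eqref{xi}, the time derivatives of $\mathfrak a$ are $O(\ep)$ forms with respect to $\norm{\na v}_{L^2(\Omega_3)}+|\xi|_0$.

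Differentiate $j\le k$ times in $t$ and take $\phi=v_{j+1}$. This gives
\begin{multline*}
\frac12\frac d{dt}\big((Mv_{j+1},v_{j+1})+\mathfrak a(v_j,v_j)\big)\\
=-\sum_{i=1}^j\binom ji(\pa_t^i\mathfrak a)(v_{j-i},v_{j+1})+O\big(\fs_k^*\fn_k+\ep(\fn_k^*)^2\big).
\end{multline*}
In the sum, integrate by parts in time to remove one derivative from $v_{j+1}$. The resulting terms, including those at the final time, are $O(\ep(\fN_k^*)^2)$. We conclude by \eqref{garding} and
\[
\sup_I\norm{v_j'}_{L^2(\Omega_3)}^2\ls\norm{\fn_{k-1}}_{L^2(I)}\norm{\fn_k}_{L^2(I)}.\qedhere
\]
\end{proof}

\subsection{High-order local energy decay}
This is the step in which the surface energy is shown to radiate.

\begin{lemma}\label{high}
For $k\ge2$ and $\ep$ small, $\fN_k^*\ls\fS_k^*+(\lambda_k/\lambda_{k-1})\fN_{k-1}^*$.
\end{lemma}
\begin{proof}
Call a quantity \emph{negligible} if, for every $\delta>0$, it is at most
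\[
\delta\fN_k^*+C_\delta(\fS_k^*+\fN_{k-1}^*)
\]
once $\ep$ is small in terms of $\delta$. Since $\fN_k^*=\fN_k+(\lambda_k/\lambda_{k-1})\fN_{k-1}^*$, it suffices to show that $\fN_k$ is negligible.

By Lemmas \ref{energy} and \ref{ell}, $\sup\fe_k$ and $\sup\fn_k$ are negligible. By Lemma \ref{press} at order $k-1$, so are $\norm{r^{-1}\pa v_j}_{2,2}$ for $j<k$, and the $L^2L^2$ and $L^\infty L^2$ norms of $\na q_{k-1}$ on $r>3$. By the trace inequality, so is the $L^2(I\times\Gamma)$ norm of $v_k$. In view of Lemma \ref{ell}, it remains to treat $\xi_k$ in $L^2(I\times\Gamma)$, and $\na v_k$ and $v_{k+1}$ in $L^2(I\times\Omega_6)$.

\emph{Step 1: the vorticity.} Let $\omega=\curl(F^TW)$. Since $F^TA=JI$,
\[
F^T\Box W=F^T(f-\cof\na W\,\na p)-J\na q,\qquad\curl(J\na q)=\na^\perp J\cdot\na q.
\]
So $\Box\omega-\curl(F^Tf)$ is an $O(\ep)$ combination of $\na W$, $\pa\na W$ and $\na q$, supported in $r\le3$. For $u=\pa_t^{k-1}\omega$, we obtain
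\begin{equation}\label{boxu}
\norm{\Box u}_{2,2}\ls\fS_k^*+\ep\fN_k^*.
\end{equation}

On $\Gamma$ we have $\omega=\pa_rW\cdot\pa_\theta\eta-\pa_\theta W\cdot\pa_r\eta$. The scalar product of $L_3V=0$ with $\pa_\theta\eta$ gives
\[
\pa_rW\cdot\pa_\theta\eta=-(p\ell+\sigma\pa_\theta n\cdot\tau)\,n\cdot\pa_\theta W.
\]
By \eqref{orth}, $\pa_r\eta$ is parallel to $n$. This proves \eqref{key}, with
\[
\beta=p\ell+\sigma\pa_\theta n\cdot\tau+\pa_r\eta\cdot n=2+O(\ep).
\]
Combining \eqref{key} with \eqref{xi}, we get
\begin{equation}\label{ubd}
|\xi_k|_0\ls|u_t|_0+\ep\fn_k^*,\qquad|u_\theta|_0\ls|\xi_{k-1}|_1+\ep\fn_k^*.
\end{equation}
Moreover,
\[
|\xi_{k-1}|_1\le|\xi_{k-1}|_0^{1/3}|\xi_{k-1}|_{3/2}^{2/3}\le\fn_{k-1}^{1/3}\fn_k^{2/3}.
\]
Hence $\norm{u_\theta}_{L^2(I\times\Gamma)}$ is negligible. It is here that we use the extra regularity given by $\sigma>0$.

\emph{Step 2: the Morawetz estimate.} Integrate \eqref{mor} on $\Omega$ over $I$:
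\begin{multline*}
\norm{r^{-1}\pa u}_{2,2}^2+\norm{u_t}_{L^2(I\times\Gamma)}^2\\
\ls\norm{(u,\pa u)(T)}_{L^2(\Omega)}^2+\norm{r^{-1}u}_{2,2}^2+\norm{u_\theta}_{L^2(I\times\Gamma)}^2+\norm{\Box u}_{2,2}\,\fN_k^*.
\end{multline*}
For $r>3$ we have $u=\curl v_{k-1}$ and $\na^\perp u=v_{k+1}+\na q_{k-1}$. So the norm at time $T$ is negligible. By the first part of the proof, Step 1 and \eqref{boxu}, the other terms are also bounded by squares of negligible quantities. Since $\omega-\curl v$ is $O(\ep)$ and supported in $r\le3$, we conclude from \eqref{ubd} that
\begin{equation}\label{gain}
\norm{\xi_k}_{L^2(I\times\Gamma)}+\norm{\pa\curl v_{k-1}}_{L^2(I\times\Omega_7)}\quad\text{is negligible.}
\end{equation}

\emph{Step 3: the gradient.} The div--curl estimate gives
\[
\norm{\na v_k}_{L^2(\Omega_6)}\ls\norm{\curl v_k}_{L^2(\Omega_7)}+|v_k^r|_{1/2}+\norm{v_k}_{L^2(\Omega_7)},
\]
and $|v_k^r|_{1/2}\ls|\xi_k|_0+|v_k|_0$. By \eqref{gain}, $\na v_k$ is negligible in $L^2(I\times\Omega_6)$.

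\emph{Step 4: the time derivative.} Let $\zeta(r)=1$ for $r\le6$ and $\zeta=0$ for $r\ge7$. Multiply
\[
v_{k+1}=\na^\perp\curl v_{k-1}+\tilde f_{k-1}-\na q_{k-1}
\]
by $\zeta^2v_{k+1}$ and integrate. The first two terms on the right are controlled by \eqref{gain} and \eqref{err}. The pressure contributes
\[
\int_\Omega q_{k-1}\na\zeta^2\cdot v_{k+1}+\int_\Gamma q_{k-1}v_{k+1}^r.
\]
The first integral is unchanged if we subtract a constant from $q_{k-1}$. It is therefore $O(\norm{\zeta v_{k+1}}_{L^2}\norm{\na q_{k-1}}_{L^2(r>3)})$.

In the second integral, insert the last line of \eqref{flat}. The part containing $g$ is at most $|g_{k-1}|_{1/2}|v_{k+1}^r|_{-1/2}\ls\ep\fn_k^*\fn_k$. In the remaining part, integrate by parts in $t$. Up to a term $O(\fn_k(T)^2)$, this gives
\[
-\int_I\int_\Gamma\big(\sigma\pa_\theta\xi_k-(2-\sigma)e_\theta\cdot\pa_\theta v_k\big)v_k^r\ls\int_I\big(|\xi_k|_0^2+|v_k|_0^2\big).
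\]
The last inequality follows by integrating by parts in $\theta$, since $\pa_\theta v_k^r=\xi_k+v_k^\theta$. Thus $\norm{\zeta v_{k+1}}_{2,2}$ is negligible.
\end{proof}

\subsection{Low-order local energy decay}
\begin{lemma}\label{low}
We have $\fN_1\ls\fS_6+\ep\fN_6$.
\end{lemma}
\begin{proof}
We first prove, for $U=0$, that
\begin{equation}\label{bb}
\norm{\fn_1}_{L^2(I)}\ls\fS_2.
\end{equation}
In this case, for divergence-free $v$,
\begin{equation}\label{Q0}
Q(v,v)=\frac12\int_\Omega|\na v+\na v^T|^2+\sigma\int_\Gamma\big((\pa_\theta v^r)^2-(v^r)^2\big)\ge0,
\end{equation}
because $v^r$ has mean zero on $\Gamma$. So for $\operatorname{Im}z>0$ and a source $e^{-izt}f(x)$ supported in $r\le3$, there is a unique solution $e^{-izt}(u,q)$ with $u\in\mathbb V$. Let $\fn_k,\fs_k$ now denote the values at $t=0$ for such a solution. We claim that
\begin{equation}\label{res}
\fn_1\ls\fs_2\qquad\text{uniformly for }\operatorname{Im}z>0.
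\end{equation}
This implies \eqref{bb}. Indeed, extend the source beyond $T$ with a comparable $H^2$ norm, which does not change the solution on $I$. Then apply Plancherel's theorem with the weight $e^{-\gamma t}$, and let $\gamma\to0$.

Suppose that \eqref{res} fails. Then there is a sequence with $\fn_1=1$ and $\fs_2\to0$. The solutions $e^{-izt}(u,q)$ decay exponentially as $t\to-\infty$, so the preceding lemmas apply to them on $(-\infty,0]$. They give
\begin{equation}\label{cpt}
\fn_2+\norm{r^{-1}(zu,\na u)}_{L^2(\Omega)}\ls1.
\end{equation}
Since $|z|\fn_1\ls\fn_2$, the frequencies are bounded. Along a subsequence, $z\to z_0$, and $(zu,\na u,q)$ converges locally, and strongly in the norm $\fn_1$. The limit is a nonzero solution of the homogeneous problem. We show that this is impossible.

\emph{Case 1: $\operatorname{Im}z_0>0$.} By \eqref{Q0}, $\operatorname{dist}(z^2,[0,\infty))\norm u_{L^2}\le\norm f_{L^2}\to0$. So the limit of $u$ vanishes. Then $q$ is constant, and it vanishes by the boundary condition.

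\emph{Case 2: $z_0$ is real and nonzero.} For $r>3$, each angular mode of $u$ along the sequence has the form
\[
\na^\perp\big((c_1r^{-|l|}+c_2H_l^{(1)}(zr))e^{il\theta}\big).
\]
This passes to the limit, with $z=z_0$. It then holds for all $r>1$, by uniqueness for ordinary differential equations. Apply Green's formula in $\Omega_R$ to this mode. The interior terms and the terms on $\Gamma$ are real, so
\[
\operatorname{Im}\int_{r=R}(\pa_ru-qe_r)\cdot\overline u\,ds=0,
\]
where the bar is complex conjugation. As $R\to\infty$, the left side tends to a nonzero multiple of $|c_2|^2$. Hence $c_2=0$ and $\curl u=0$. On $\Gamma$ we have $\curl u=-2\xi$, while $\xi=(l^2+|l|)c_1e^{il\theta}$. So $u=0$, and again $q=0$.

\emph{Case 3: $z_0=0$.} The limit of $zu$ has zero gradient. It is a constant $c$ with $r^{-1}c\in L^2(\Omega)$, by \eqref{cpt}, so $c=0$. The limit of $\na u$ is therefore the gradient of a stationary Stokes solution $u=\na^\perp\psi$, with $\Delta^2\psi=0$ and $r^{-1}\na^2\psi\in L^2$. The last condition leaves only the following radial profiles:
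\[
1,\ \log r\quad(l=0);\qquad r^{-1},\ r,\ r\log r\quad(|l|=1);\qquad r^{-|l|},\ r^{2-|l|}\quad(|l|\ge2).
\]
The profile $r\log r$ is the Stokeslet, which carries a nonzero force $\int_{r=R}(\pa_ru-qe_r)\,ds$. This force is independent of $R$. It vanishes at $R=1$, since by $L_3V=0$ the integrand is a $\theta$-derivative. So the Stokeslet is absent.

In every mode, $u$ is now a constant plus $O(r^{-1})$, $\na u=O(r^{-2})$, and $q$ is a constant plus $O(r^{-2})$. Green's formula gives $Q(u,\overline u)=0$. By \eqref{Q0}, $u$ is a rigid motion, so $\na u=0$ and $q=0$. This proves \eqref{res}.

For general $U$, regard \eqref{flat} as the problem at $U=0$, and remove $g$ by \eqref{lift}. Then \eqref{bb} and \eqref{err} give
\[
\norm{\fn_1}_{L^2(I)}\ls\norm{\tilde f}_{H^2(I\times\Omega)}+\norm g_{H^5(I\times\Gamma)}\ls\fS_6+\ep\fN_6,
\]
since $\lambda_j=1$ for $j\le6$. Lemma \ref{energy} with $k=1$ bounds $\sup\fe_1$ and completes the proof.
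\end{proof}

\subsection{Synthesis}
\begin{proof}[Proof of Proposition \ref{local}]
Iterating Lemma \ref{high}, we get $\fN_k^*\ls\fS_k^*+\lambda_k\fN_1$. By Lemma \ref{low} and $\lambda_6=1$, we have $\lambda_k\fN_1\ls\fS_k^*+\ep\fN_k^*$. For small $\ep$ this yields $\fN_k^*\ls\fS_k^*$, uniformly in $T$. Lemma \ref{press} gives the remaining bound.
\end{proof}

\section{Global well-posedness for the elastodynamic system}
\subsection{Solution of the linearized system}
\begin{proof}[Proof of Theorem \ref{tame}]
Let $k\ge7$, and assume \eqref{weights}. All sources vanish for $t\le0$.

\emph{Step 1: the operator $L(U^\flat)$.} Let $y=(f,h,0)$, with $h$ supported in $r\ge2$. Extend $f$ to $\R^2$ and solve the whole-plane system by Lemma \ref{plane}. The solution is divergence-free for $r<2$. Apply Lemma \ref{cut} to it on $3/2<r<2$, obtaining $(\tilde v,\tilde q)$.

The pair $V_1=(\cK\tilde v,\tilde q)$ equals $(c(t),0)$ for $r\le3/2$. Hence
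\[
L(U^\flat)V_1=(f-f',h,0),
\]
with $f'$ supported in $r\le3$. The only second derivatives in $f'$ are $\Box\tilde v$ and $c_{tt}$. So $\norm{f'}_{H^k}\ls\norm y_{\cY^k}^*$, with no loss of derivatives.

Let $V_2=(\cK v,q)$ be the solution given by Proposition \ref{local} for the source $f'$. Extend $q$ and the stream function of $v'$ into the disc by a Sobolev extension operator. Then $A:\na\cK v=0$ holds in $\R^2$. The linear map $\mathcal Ey=V_1+V_2=(W,q)$ satisfies $L(U^\flat)\mathcal Ey=y$, and
\begin{equation}\label{E}
[\mathcal Ey]_{k;\{r>3/2\}}+\norm{\pa W}_{H^k(\R\times\{r<2\})}+\norm{(q,\na q)}_{H^{k-1}(\R\times\{r<2\})}\ls\norm y_{\cY^k}^*.
\end{equation}

\emph{Step 2: the operator $L(U)$.} Put $\mathcal Dy=(B(U^\sharp,\mathcal Ey),0)$. This is again a source of the type considered in Step 1. By Lemma \ref{null} and \eqref{E},
\[
\norm{\mathcal Dy}_{\cY^k}^*\ls\ep\norm y_{\cY^k}^*.
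\]
By \eqref{split}, $V=\mathcal E(I+\mathcal D)^{-1}y$ solves $L(U)V=y$. This solution does not depend on $k$ or $\Lambda$, and it satisfies \eqref{E}. In particular, $[V]_{k-1;\R^2}\ls\norm y_{\cY^k}^*$. The equations and Lemma \ref{null} then control $\Box W+\na q$ and $\Div W$. Therefore $\norm V_{\cX^{k-1}}\ls\norm y_{\cY^k}^*$.

\emph{Step 3: general sources.} Let $y=(f,h,g)$. Fix a bump function $\rho$ of integral one in $2<r<3$, and put
\[
h_1=\chi h-\Big(\int\chi h\Big)\rho.
\]
Then $h-h_1$ is supported in $r\ge2$, while $h_1$ has compact support and mean zero. Bogovskii's operator \cite{Galdi} gives a compactly supported $v_0$ with $\Div v_0=h_1$. Thus $L_2(A^{-T}v_0,0)=h_1$. Subtract this pair, and remove the resulting boundary source by \eqref{lift}. These operations cost at most ten derivatives and reduce the problem to Step 2. By interpolation,
\[
\norm V_{\cX^{k-1}}\ls\sum_{j\le k}\frac{\lambda_k}{\lambda_j}\norm y_{\cY^{j+10}}\ls\norm y_{\cY^{k+10}}+\lambda_k\norm y_{\cY^{16}}.
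\]
Finally, fix $\ep=\ep_K$ and choose $\Lambda$ by $\Lambda^{k-6}=1+\bg U_{k+20}/\ep$. By interpolation, \eqref{weights} holds with $C\ep$ in place of $\ep$. The theorem follows.
\end{proof}

\subsection{Existence}
We prove the existence part of Theorem \ref{thm1}. Let $d$ be a large absolute integer, and set
\[
\mu=m+9d,\qquad K=2\mu+9d,\qquad N=K+10.
\]
In this subsection $\norm\cdot_k$ is the norm of $\cX^k$ or of $\cY^k$.

Extend the pair in Definition \ref{adm} to $u_0=(w^0,\pi^0)$ on $\R\times\R^2$, with compact support in time. Then $\norm{u_0}_K\ls\ep$. For $j\le N$, the functions
\[
h^{(j)}=\pa_t^j\big(\det\na(\eta_a+w^0)-\det\na\eta_a\big)\big|_{t=0}
\]
are supported in the closed unit disc. They are divergences of $L^2$ fields, so they have mean zero. Let $h^\circ$ be $\sum_{j\le N}h^{(j)}t^j/j!$ multiplied by a cut-off in time.

Let $u=(w,\pi)$ be equal to $u_0$ for $t\le0$. With $\eta=\eta_a+w$ and $p=p_a+\pi$, define
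\[
\cP(u)=1_{t\ge0}\Big(\Box\eta+A\na p-\mathfrak f,\ \ \det\na\eta-\det\na\eta_a-h^\circ,\ \ -\pa_r\eta-p(\pa_\theta\eta)^\perp-\sigma\pa_\theta\tau\Big).
\]
If $\cP(u)=0$, then $(\eta,p)$ solves \eqref{main}. The compatibility conditions give $\norm{\cP(u_0)}_K\ls\ep$.

Put $L=L(U_a+u)$. Suppose that $\norm u_{2d}$ and $\norm V_{2d}$ are small, and that $V$ vanishes for $t\le0$. Lemma \ref{null}, interpolation, and the standard composition estimates on $\R\times\Gamma$ give
\begin{equation}\label{NM1}
\begin{gathered}
\norm{\cP(u)}_k\ls\ep+\norm u_{k+d}\quad(k\le K-d),\\
\norm{LV}_d\ls\norm V_{2d},\qquad\norm{\cP(u+V)-\cP(u)-LV}_d\ls\norm V_{2d}^2.
\end{gathered}
\end{equation}

The state $U_a+u$ need not satisfy \eqref{orth}. Let $\hat U$ be obtained from it by adding
\[
-(r-1)\zeta_0(r)\,\big((\pa_r\eta\cdot\tau)\tau\big)\big|_\Gamma
\]
to the displacement. Then $\hat U$ satisfies \eqref{orth}. For $t\ge0$, the factor $-\pa_r\eta\cdot\tau$ is the tangential part of the third component of $\cP(u)$. By Theorem \ref{tame}, the correction $V=-\Psi(\hat U)\cP(u)$ therefore satisfies
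\begin{equation}\label{NM2}
\begin{gathered}
\norm V_k\ls\norm{\cP(u)}_{k+d}+\norm u_{k+d}\norm{\cP(u)}_d\quad(k\le K-2d),\\
\norm{LV+\cP(u)}_d=\norm{(L-L(\hat U))V}_d\ls\norm{\cP(u)}_{2d}\norm V_{2d}.
\end{gathered}
\end{equation}

Let $\nu_{i+1}=\nu_i^{3/2}$, and define $u_{i+1}=u_i+\cS_{\nu_i}V_i$, where $V_i$ is the correction associated with $u_i$. We claim that
\begin{equation}\label{ind}
\norm{\cP(u_i)}_d\le\ep'\nu_i^{-\mu},\qquad\ep+\norm{u_i}_K\le\ep'\nu_i^{5d},\qquad\text{where }\ep'=C_0\nu_0^\mu\ep.
\end{equation}
Here $C_0$ is chosen so that \eqref{ind} holds for $i=0$. Next $\nu_0$ is chosen large, and finally $\ep_0$ is chosen so small that $\ep'\ll1$.

Assume \eqref{ind} up to the index $i$. By \eqref{NM1} and \eqref{NM2},
\[
\norm{V_i}_0\ls\ep'\nu_i^{-\mu},\qquad\norm{V_i}_{K-2d}+\norm{\cP(u_i)}_{K-d}\ls\ep'\nu_i^{5d}.
\]
By \eqref{smooth}, we obtain
\begin{equation}\label{inc}
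\norm{u_{i+1}-u_i}_k\ls\ep'\nu_i^{k-\mu}.
\end{equation}
Since $\mu>2d$, this keeps $\norm{u_{i+1}}_{2d}$ small. Also by \eqref{smooth},
\begin{gather*}
\norm{u_{i+1}}_K\ls\ep'\nu_i^{7d},\qquad\norm{V_i-\cS_{\nu_i}V_i}_{2d}\ls\ep'\nu_i^{-2\mu},\\
\norm{V_i}_{2d}+\norm{\cP(u_i)}_{2d}\ls\ep'\nu_i^{2d-\mu}.
\end{gather*}
The residual $\cP(u_{i+1})$ is the sum of $LV_i+\cP(u_i)$, $L(\cS_{\nu_i}-I)V_i$ and a quadratic remainder. Hence
\[
\norm{\cP(u_{i+1})}_d\ls\ep'\nu_i^{4d-2\mu}.
\]
Since $7d<\frac32\cdot5d$ and $2\mu-4d>\frac32\mu$, a large $\nu_0$ gives \eqref{ind} for $i+1$.

By \eqref{inc}, $u_i$ converges in $\cX^{\mu-1}$ to some $u$ with $\cP(u)=0$ and $\norm u_m\ls\ep$. This contains \eqref{bound}. Moreover $|\na\eta-I|\le\frac12$ on all of $\R^2$, so each $\eta(t,\cdot)$ is a diffeomorphism of the plane.

\subsection{Uniqueness}
Take two solutions in the class of Theorem \ref{thm1} that agree up to a time $t_0$. Let $V=(W,q)$ be their difference, and linearize at their average. For a short time after $t_0$, the quantities $J$ and $\ell$ of the average stay away from zero. Every term of \eqref{main} except $\tau$ is at most quadratic. Hence
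\[
L_1V=0,\qquad L_2V=0,\qquad L_3V=\pa_\theta\mathfrak r,\qquad|\mathfrak r|\ls|\pa_\theta W|^3.
\]
Put $v=A^TW$ and test with $A^{-T}v_t$. Write the term $-\int p\cof\na W:\na\Phi$ of $Q$ in its integrated form, which contains only $\na p$ and $p|_\Gamma$. The proof of \eqref{garding}, with $W$ in place of $W'$, needs no smallness. So for large $C$ the energy
\[
\mathfrak E=\norm{A^{-T}v_t}_{L^2}^2+Q(W,W)+C\norm W_{L^2}^2
\]
controls $\norm{v_t}_{L^2}^2+\norm v_{H^1}^2+|v^r|_1^2$. As in Lemma \ref{energy}, and since $\pa_\theta(A^{-T}v_t)$ is bounded on $\Gamma$,
\[
\mathfrak E'\ls\mathfrak E+\norm{\na W}_{L^\infty}^3\ls\mathfrak E+\norm{\na W}_{L^2}^2\norm{\na W}_{H^3}\ls\mathfrak E.
\]
Thus $W=0$ shortly after $t_0$, and then $q=0$ by the equation and the boundary condition. A continuity argument completes the proof of Theorem \ref{thm1}.\qed

\subsection{Asymptotic behavior}
\begin{proof}[Proof of Theorem \ref{thm2}]
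By \eqref{bound}, for each $R$ the function $\norm{\pa w(t)}_{H^{m-1}(\Omega_R)}^2$ and its derivative are integrable in time. So it tends to zero. This gives the convergence of the boundary. Together with the bound $|\pa w|\ls\ep\jr^{-1/2}$, it also gives the decay in $L^\infty$.

For scattering, we use the extension $u=(w,\pi)\in\cX$. The energy of $(I-\mathbb P)w=\na\Delta^{-1}\Div w$ and its derivative are integrable in time, because $\Div w\in\cH$. So this energy tends to zero. On the other hand, $\Box\mathbb Pw=\mathbb Pf$ with $f=\Box w+\na\pi\in\cF$. By Lemma \ref{plane}, the contribution of $[t_1,t_2]$ to Duhamel's integral has energy norm $O(\norm{1_{[t_1,t_2]}f}_\cF)$. This tends to zero as $t_1\to\infty$. Hence $\mathbb Pw$ is asymptotic in the energy norm to a divergence-free solution $w^+$ of the wave equation.
\end{proof}

\end{document}
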